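\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Sig}{\Sigma}
\newcommand{\bn}{\boldsymbol{n}}
\newcommand{\bp}{\boldsymbol{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\proofend}{\hfill$\Box$\bigskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\begin{document}
\title{Counting curves of any genus and $p$-rank\\ on del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
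\maketitle

\begin{abstract}
We count curves of any genus on del Pezzo surfaces in arbitrary characteristic $p$. There are two steps. (1) We show that the Shoval--Shustin recursion on $\PP^2_{a,1}$ holds for all $p$, and that the complex Gromov--Witten invariants count curves, with multiplicities, on every del Pezzo surface. On a generic surface, in anticanonical degree $\ge4$, all multiplicities are one. (2) We refine the count by the $p$-rank, for generic surfaces of degree $\ge3$, and of degree $2$ if $p$ is odd. For the plane, the refined numbers are read off from the Block--G\"ottsche polynomials. In particular, smooth plane curves of any degree attain every $p$-rank.
\end{abstract}

\tableofcontents

\section{Introduction}

A del Pezzo surface $\Sig$ is either the quadric or the plane $\PP^2_k$ blown up at $0\le k\le8$ points in general position. Over $\mathbb C$, the irreducible curves of genus $g$ and class $D$ through $-DK+g-1$ generic points are counted by the Gromov--Witten invariant $GW_g(\Sig,D)$. These invariants were computed by Caporaso and Harris \cite{CH} for the plane and by Vakil \cite{Va} for $k\le6$. Shoval and Shustin \cite{SS} reached $k=7$ by a recursion on the surface $\PP^2_{a,1}$, the blow-up of $a$ points of a conic and one further point. Later Brugall\'e \cite{Br} treated $k=8$, and Parker \cite{Par} computed the invariants of all blow-ups of the plane.

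The passage from invariants to curves rests on dimension estimates which use generic smoothness, and so require characteristic zero. In characteristic $p$, Tyomkin \cite{Ty} proved the dimension estimate on toric surfaces, and found toric surfaces on which a generic curve of given genus is not immersed. Christ, He and Tyomkin \cite{CHT} showed that this does not happen in the plane. Rational curves on del Pezzo surfaces were studied in \cite{BLRT}.

In this paper we remove the restriction on the characteristic from the recursion of \cite{SS} (Theorem \ref{trel}) and from the count of curves on all del Pezzo surfaces (Theorem \ref{tgenus}). We then solve a finer problem. A curve of genus $g$ has a $p$-rank $0\le f\le g$, and it turns out that the dimension of a family of curves is governed by $f$ rather than by $g$. So there is a finite number $N_{g,f}(\Sig,D)$ of curves of genus $g$ and $p$-rank $f$ through $-DK+f-1$ generic points, counted with multiplicities. Our main result, Theorem \ref{trank}, says that
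$$\sum_{g\ge f}\frac{N_{g,f}(\Sig,D)}{(p-1)(p^2-1)\cdots(p^{g-f}-1)}\,(q-2+q^{-1})^{g-f}$$
does not depend on $p$, and expresses it through Hodge integrals of the complex surface. It applies to classes with $-DK\ge4$ on generic surfaces of degree $\ge3$, and of degree $2$ when $p$ is odd. The value at $q=1$ is $GW_f(\Sig,D)$. For the plane, the whole sum is the Block--G\"ottsche polynomial \cite{BG}, by a theorem of Bousseau \cite{Bo}. For example, $q+10+q^{-1}$ records that a pencil of cubics has $12$ nodal and $p-1$ supersingular members. As a consequence, we obtain for plane curves an analogue of the theorem of Faber and van der Geer \cite{FG} on the $p$-rank strata of $\mathcal M_g$.

The main new points are the dimension estimate in terms of the $p$-rank and the proof that the curves attaining it are immersed. The estimate develops the tropical method of Mikhalkin and of \cite{Ty}, and borrows the idea of floor decomposition of Brugall\'e and Mikhalkin (see \cite{Br}). The enumeration uses the Ekedahl--van der Geer class of the $p$-rank strata \cite{vdG} and Pandharipande's formula for contracted components \cite{Pa}. The cases left open are listed in Remark \ref{ropen}.

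\section{Curves of given genus and $p$-rank}

\subsection{General setting}

{\bf Notation.} The field $\kk$ is algebraically closed, of characteristic $p>0$ and of infinite transcendence degree. The surface and all auxiliary data are defined over an algebraically closed subfield $\kk_0$ of finite transcendence degree, and ``generic'' means generic over $\kk_0$. Chow groups have rational coefficients. Put
$$a_+=\max(a,0),\qquad \kappa_j=\prod_{i=1}^j(p^i-1),\qquad S(u)=\frac{\sin(u/2)}{u/2}\ .$$

For a curve $C\in|D|$ on a rational surface $\Sig$, let $\td C$ be the dimension of the closure over $\kk_0$ of the point $C\in|D|$. If $C_1\cup\dots\cup C_s$ contains $n$ generic points, then $\sum\td C_i\ge n$. Conversely, if $C$ is integral and $\td C=n$, then $n$ independent generic points of $C$ form a generic point of $\Sig^n$, and $C$ is defined over a finite extension of $\kk_0(\Sig^n)$.

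The {\it $p$-rank} of a connected nodal curve is the rank of a high power of Frobenius on $H^1(\cO)$. The letter $r$ stands either for the arithmetic genus or for the $p$-rank. In both cases:
\begin{itemize}
\item $r$ is the sum of its values on the normalized components and of the first Betti number $b_1$ of the dual graph;
\item $r$ does not increase under specialization;
\item $r(C')\ge r(C)$ for a finite surjection $C'\to C$ of smooth curves.
\end{itemize}
The genus and the $p$-rank of a counted curve $C\subset\Sig$ are those of its normalization $\bn:\hat C\to C$.

Let $Z_j$ be the variety of $p$-linear endomorphisms $F$ of $H_0=\kk^g$ whose high powers have rank $\le g-j$. It is the image of the variety $\widetilde Z_j$ of pairs
\begin{equation}\label{eflag}
(F,\ H_0\supset H_1\supset\dots\supset H_j),\qquad \dim H_i=g-i,\quad FH_{i-1}\subset H_i\ ,
\end{equation}
which is a vector bundle over a flag variety. Generically $H_i=F^iH_0$, so $\widetilde Z_j\to Z_j$ is birational. Hence $Z_j$ is irreducible of codimension $j$.

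\medskip\noindent
{\bf Surfaces under consideration.} We call a curve $B\in|-K|$ on a smooth rational surface {\it good} if it is reduced and has at most nodes. It is then a smooth elliptic curve or a cycle of rational curves, possibly with one component. We call it {\it ordinary} if it is a cycle or an ordinary elliptic curve. A plane cubic is ordinary if and only if its Hasse invariant is nonzero. Every del Pezzo surface contains a smooth anticanonical curve \cite[Theorem 1.4]{KN}. We shall also use two conditions on a del Pezzo surface:
\begin{enumerate}
\item[(G)] some good curve is irreducible and singular, and every point lies on a good curve;
\item[(O)] (G) holds, and every point lies on an ordinary curve.
\end{enumerate}

\begin{lemma}\label{lgen}
The quadric and the blow-ups $\PP^2_k$ at $k\le8$ generic points satisfy (G). They satisfy (O) if $K^2\ge3$, and if $K^2=2$ and $p$ is odd.
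\end{lemma}

{\bf Proof.} Both conditions pass to blow-downs. The singular plane cubics other than irreducible nodal ones form a family of dimension $7$. So each cubic of the pencil through eight generic points is smooth or irreducible nodal, and is smooth at these points. The pencil meets the discriminant, and this gives (G).

Let $k=7$, and suppose that no ordinary curve passes through some point. The anticanonical curves through this point give a line in the Hasse hypersurface in $\PP^9$. By (G) this line contains a smooth cubic, so it has finitely many base points. Seven of them are generic, hence such lines form a family of dimension $\ge14$ in some component $X$ of the hypersurface. Since $\dim X=8$, some smooth cubic lies on a $7$-dimensional family of these lines, and $X$ is a cone with vertex at this cubic. The vertices of $X$ form a $PGL_3$-invariant linear space. It contains an $8$-dimensional orbit, so it is a hyperplane. Its equation is $SL_3$-invariant, hence is the coefficient of $xyz$. The substitution $x\mapsto x+y$ in $x^2z$ now shows that $p=2$.

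Let $p=2$, and let $\Sig=\{\Phi=0\}$ be a generic cubic surface. The Hasse invariant of the plane section $\sum u_ix_i=0$ is $\sum u_ia_i$, where $a_i$ is the coefficient of $x_0x_1x_2x_3/x_i$ in $\Phi$. The point $(a_0:\dots:a_3)$ is not on $\Sig$, as one sees by varying the coefficient of $x_0^3$. This gives (O). \proofend

\noindent
{\bf Families of curves.} Let $\Sig$ be a del Pezzo surface, and put
$$n(D,r)=-DK+r-1\ .$$
Denote by $V_g\subset\Mb_g(\Sig,D)$ the open set of stable maps which have a smooth source and are birational onto the image. Let $V_{g,f}\subset V_g$, $0\le f\le g$, be the locus of $p$-rank $\le f$. Locally it is the preimage of $Z_{g-f}$ under the map given by the matrix of Frobenius. For $z\in\Sig$, let $H_z$ be the pull-back to $\Mb_g(\Sig,D)$ of the hyperplane in $|D|$ formed by the curves through $z$.

\subsection{Dimension count and generic elements}

\begin{proposition}\label{pdim}
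Let $B$ be a good curve on a smooth projective rational surface, and let $C\not\subset B$ be an integral curve. Let $\ell$ be the number of points of $\bn^{-1}(B)$, not counting those mapped to smooth points of $B$ defined over $\kk_0$. Then
$$\td C\le r(\hat C)+(\ell-1)_+\ ,$$
where $r$ is the genus. If $B$ is ordinary, the same holds for the $p$-rank.
\end{proposition}

{\bf Proof.} Let $n=\td C>0$, and take independent generic points $z_1,\dots,z_n$ of $C$. We shall degenerate $C$ along a valuation of $\kk_0(\Sig^n)$, trivial on $\kk_0$.

\smallskip
{\it Step 1: Flows.} Consider a connected graph with legs. A {\it flow} assigns a vector of a $\Q$-vector space to each oriented edge and leg, so that reversing the orientation changes the sign, and the outgoing values at each vertex add up to zero. If at most $\ell$ legs have nonzero value, then all values span a space of dimension
\begin{equation}\label{eflow}
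\le b_1+(\ell-1)_+\ .
\end{equation}
Indeed, the values on a spanning tree are determined by the others, and the values on the legs add up to zero.

\smallskip
{\it Step 2: $B$ is a cycle.} After blowing up nodes of the cycle, the surface becomes a blow-up of a toric surface at smooth points of its boundary, and the cycle becomes the strict transform of the boundary. This is \cite[Proposition 1.3]{GHK}; its proof, by elementary transformations of ruled surfaces, does not depend on the characteristic. Let $x,y$ be coordinates on the torus. Choose a real valuation $v$ for which the $2n$ numbers $v(x(z_i)),v(y(z_i))$ are linearly independent over $\Q$.

Let $\Gamma$ be a skeleton of $\hat C$, with legs at the zeros and poles of $x$ and $y$. The map $h=(v(x),v(y))$ factors through the retraction onto $\Gamma$. It is affine on each edge or leg $e$, with slope $w_e\in\mathbb Z^2$, and the outgoing slopes at each vertex add up to zero \cite[Theorem 5.15]{BPR}. So $\det(w_e,h)$ is constant on $e$, and these numbers form a flow. Its value on a leg of slope $(w_1,w_2)$ is the valuation of $y^{w_1}x^{-w_2}$ at the corresponding point of $\hat C$. This is zero if the point is mapped to a $\kk_0$-point of a one-dimensional orbit, and at most $\ell$ legs are not of this kind.

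Each $h(z_i)$ lies on the image of an edge or leg of nonzero slope. The flow there is a nontrivial integral combination of $v(x(z_i))$ and $v(y(z_i))$. These $n$ values are independent. Since $b_1(\Gamma)\le r(\hat C)$, the claim follows from (\ref{eflow}).

\smallskip
{\it Step 3: $B$ is smooth.} Let $\kk_1$ be an algebraic closure of $\kk_0(B^n)$, and let $\xi_1,\dots,\xi_n\in B(\kk_1)$ be the tautological points. Their classes are independent in
$$G=(\Pic B_{\kk_1}/\Pic B_{\kk_0})\otimes\Q\ .$$
Embed $\kk_0(\Sig^n)$ into $\kk_1((t))$ so that $z_i$ becomes an arc centered at $\xi_i$ and having contact of order $i$ with $B$. After a base change of ramification index $\varepsilon$, the map $\bn$ extends to a regular semistable model in which the points $z_i$ and the points $q_j\in\bn^{-1}(B)$ give disjoint sections. Write
$$\bn^*B=\sum_j w_jq_j+\sum_v\varphi(v)C_v\ ,$$
where $C_v$ are the components of the central fibre. In the dual graph, give the leg $q_j$ the weight $w_j$, and an edge $e$ from $v$ to $v'$ the weight $w_e=\varphi(v')-\varphi(v)$. Let $q_e$ be the node or marked point corresponding to $e$. It is mapped to $B$ if $w_e\ne0$. On $C_v$, the bundle $\bn^*\cO(B)$ has the divisor $\sum w_eq_e$, summed over the outgoing edges and legs.

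We claim that $e\mapsto w_e[\bn(q_e)]\in G$ is a flow. If $C_v$ is contracted, the points $\bn(q_e)$ coincide and $\sum w_e=0$. If $C_v$ covers $B$, then $\sum w_e\bn(q_e)$ represents a power of $\cO_B(B)$. Otherwise this divisor is cut on $B$ by $\bn_*C_v$, and its class comes from $\Pic\Sig$. In each case the sum vanishes in $G$. At most $\ell$ legs have nonzero value. By (\ref{eflow}), at most $b_1+(\ell-1)_+$ of the points $\xi_i$ have the form $\bn(q_e)$ with $w_e\ne0$.

Take any other $\xi_i$. The section $z_i$ meets a component with $\varphi=i\varepsilon$. Go from it through contracted components to a non-contracted one. The nodes on the way are mapped to $\xi_i$ and so have weight zero. Thus the last component has $\varphi=i\varepsilon>0$. It covers $B$, and hence has $r\ge1$. Different $i$ give different components, so
$$n\le\sum_vr(C_v)+b_1+(\ell-1)_+\le r(\hat C)+(\ell-1)_+\ .$$
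\proofend

On a del Pezzo surface we obtain, for every integral curve $C\in|D|$,
\begin{equation}\label{ebound}
\td C\le n(D,r(\hat C))\ .
\end{equation}
Here $r$ may be the $p$-rank as soon as $\Sig$ contains an ordinary curve.

\begin{corollary}\label{cdim}
On any del Pezzo surface, all components of $V_g$ have dimension $n(D,g)$. All components of all $V_{g,f}$ have dimension $n(D,f)$ if and only if $\Sig$ contains an ordinary anticanonical curve.
\end{corollary}

{\bf Proof.} The upper bounds are (\ref{ebound}). The lower bounds hold because $n(D,g)$ is the virtual dimension and $Z_j$ has codimension $j$ in a smooth variety. If there is no ordinary curve, then $V_{1,0}=V_1\ne\emptyset$ for $D=-K$. \proofend

\begin{proposition}\label{pimm}
Let $r$ be the genus and assume (G), or let $r$ be the $p$-rank and assume (O). If $-DK\ge4$ and equality holds in (\ref{ebound}), then $\bn:\hat C\to\Sig$ is an immersion.
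\end{proposition}

{\bf Proof.} Put $n=\td C\ge3$. Suppose that the branch of $C$ at $q\in\hat C$ is singular, and let $x=\bn(q)$.

\smallskip
{\it Step 1: The point $x$ is generic.} Otherwise adjoin $x$ to $\kk_0$, which lowers $\td C$ by at most one. Take a good (respectively, ordinary) curve through $x$, defined over the new field. The singular branch meets it with multiplicity $\ge2$, and with multiplicity $\ge4$ if $x$ is its node. So $\ell\le-DK-2$, and Proposition \ref{pdim} gives $n-1\le n-2$, a contradiction.

\smallskip
{\it Step 2: Moving $x$ to a node.} Let $B$ be an irreducible good curve with a node $x_0$. Let $W\subset\Mb_{g,1}(\Sig,D)$ be the closure of $(\bn,q)$ over $\kk_0$. The evaluation $W\to\Sig$ is dominant, and the curves in its generic fibre pass through $n-2$ generic points. By properness, $(\bn,q)$ specializes to a map $\bn_0:\hat C_0\to\Sig$ whose image contains $n-2$ generic points and whose marked point goes to $x_0$. We realize this by a regular semistable model over a complete discrete valuation ring.

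Let $A$ be the connected component of $\bn_0^{-1}(x_0)$ containing the marked point. Let $Y$ be the divisor germ at $x_0$ obtained by pushing forward the non-contracted branches which meet $A$. A henselian neighborhood of $A$ maps onto a deformation of $Y$ whose general fibre has a singular branch. Therefore {\it $Y$ is neither a smooth reduced germ nor a node}.

Let $C_1,\dots,C_s$, $s\ge1$, be the non-contracted components which are not mapped onto $B$. Let $C_i$ have degree $a_i$ over its image $\bar C_i$, put $d_i=B\bar C_i$, and let $m$ be the multiplicity of $B$ in $(\bn_0)_*\hat C_0$. Put
$$\epsilon_i=d_i-1-(\ell(\bar C_i)-1)_+\ge0\ .$$
Proposition \ref{pdim} gives $n-2\le\sum_i(r(C_i)+d_i-1-\epsilon_i)$. On the other hand, $n\ge mK^2+\sum a_id_i+\sum r(C_i)+b_1-1$. Hence
\begin{equation}\label{eloss}
mK^2+(s-1)+b_1+\sum_i\big((a_i-1)d_i+\epsilon_i\big)\le2\ .
\end{equation}

\smallskip
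{\it Step 3: The branches at $A$.} A branch of $\bar C_i$ at $x_0$ meets $B$ with some multiplicity $c\ge2$ and contributes at least $c-1$ to $\epsilon_i$. If it is singular, then $c\ge4$. By (\ref{eloss}), such a branch is smooth and $a_i=1$. Two branches of the curves $C_i$ cannot both meet $A$, since then $\sum\epsilon_i\ge2$ and $(s-1)+b_1\ge1$.

Suppose that exactly one meets $A$. As $Y$ is not smooth, $m\ge1$. So $m=1$, $b_1=0$ and $c=2$. Since $b_1=0$, only one branch of the component over $B$ meets $A$. Thus $Y$ is a node, a contradiction.

Hence $Y$ is supported on $B$ and is not reduced. Now (\ref{eloss}) forces
$$m=2,\quad K^2=s=a_1=1,\quad b_1=\epsilon_1=0\ .$$
In particular, $C_1$ meets $B$ transversally at smooth points.

\smallskip
{\it Step 4: The remaining case.} Let $T$ be the connected component of $\bn_0^{-1}(B)$ containing $A$. It has degree two over $B$. Since $b_1=0$ and a branch of $B$ is doubled at $A$, the map $T\to B$ lifts to the normalization of $B$. Also, $T$ meets $C_1$ at exactly one point.

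Near each component of $T\cap\bn_0^{-1}(x_0)$, the lift selects a branch of $B$. Subtract from $\bn^*B$ the pull-back of the other branch. We get an effective divisor $\mathcal B$ on the model, with
$$\mathcal B\cdot T=2(B^2-2)=-2\ .$$
The only prime divisor of $\mathcal B$ which can meet $T$ negatively is the component of $T$ crossing $C_1$. Its intersection number with $T$ is $-1$. Its multiplicity in $\mathcal B$ is at most one, because $C_1$ is transversal to $B$. So $\mathcal B\cdot T\ge-1$, a contradiction. \proofend

\subsection{Enumerative numbers}

By Corollary \ref{cdim}, the following intersections are finite.

\begin{definition}
Let $z_1,z_2,\dots$ be generic points of a del Pezzo surface $\Sig$.

(1) $N_g(\Sig,D)$ is the length of the scheme $V_g\cap H_{z_1}\cap\dots\cap H_{z_n}$, where $n=n(D,g)$.

(2) Assume (O) and $-DK\ge4$, and let $n=n(D,f)$. Then
$$N_{g,f}(\Sig,D)=\sum_C\mu(C)\ ,$$
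where $C$ runs over the integral curves of class $D$, genus $g$ and $p$-rank $f$ through $z_1,\dots,z_n$, and $\mu(C)$ is the local intersection number on $V_g$ of $H_{z_1},\dots,H_{z_n}$ and the pull-back of $[Z_{g-f}]$.
\end{definition}

In (2), $C$ is immersed by Proposition \ref{pimm}. Its normal bundle has degree $2g-2-DK>2g-2$, so $V_g$ is smooth at $C$. Thus $\mu(C)$ is a positive integer.

Let $\cH$ be the bundle on $\Mb_g(\Sig,D)$ with fibres $H^1(\cO_{\hat C})$, and let $\lambda_j=c_j(\cH^\vee)$. For the complex del Pezzo surface $\Sig_{\mathbb C}$ of the same type, put
$$GW_{g,f}(\Sig,D)=\int_{[\Mb_g(\Sig_{\mathbb C},D)]^{\vir}}\lambda_{g-f}\,H_z^{\,n(D,f)}\ .$$
The class $H_z$ is the usual point insertion, so $GW_{g,g}=GW_g$.

The surface $\Sig$ lifts to the ring $R$ of Witt vectors of $\kk$. The stack of stable maps is proper over $R$ and has finite stabilizers \cite{AO}. So $GW_{g,f}$ can be computed over $\kk$, by integrating over the specialization of the virtual class. On the Deligne--Mumford locus this specialization is the usual virtual class, since the obstruction theory is defined over $R$. All our intersections will be supported in that locus.

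\subsection{Degeneration}

\begin{proposition}\label{pdeg}
Let $r$ be as in (\ref{ebound}). Let $\bn:\hat C\to\Sig$ be a stable map of class $D$ with $r(\hat C)\le\rho$, whose image contains $n(D,\rho)$ generic points. Then $\hat C$ has only one non-contracted component. This component is smooth, is birational onto its image, and has $r=\rho$. Each connected component of the contracted part meets it once and has $r=0$.
\end{proposition}

{\bf Proof.} Let $C_1,\dots,C_s$ be the normalized non-contracted components, with images $\bar C_i$. By (\ref{ebound}) and the ampleness of $-K$,
$$-DK+\rho-1\le\sum_{i=1}^s\big(-\bar C_iK+r(C_i)-1\big)\le-DK+\rho-s\ .$$
So $s=1$, $\bar C_1\in|D|$ and $r(C_1)=\rho$. The last equality forces $b_1=0$, and $r=0$ on all other components. \proofend

\subsection{Deformation}

When $r$ is the $p$-rank, Proposition \ref{pdeg} allows contracted curves of any genus. We need two lemmas to find their contribution.

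Let $\cH$ be a vector bundle of rank $g$ with a $p$-linear endomorphism $F$. The variety $Z_j$ defines a locally trivial subfibration of $\operatorname{Hom}(\cH^{(p)},\cH)$. Intersecting it with the section $F$ gives an operation $\zeta_j(\cH)$ on cycle classes. It takes values in the Chow groups of the locus $F\in Z_j$, and commutes with proper push-forward. Put $\Lambda_j(\cH)=\zeta_j(\cH)/\kappa_j$. For abelian varieties, the first claim below is the Ekedahl--van der Geer formula \cite{vdG}.

\begin{lemma}\label{lclass}
(1) If one forgets the support, $\Lambda_j(\cH)$ becomes $c_j(\cH^\vee)$.

(2) For an $F$-equivariant exact sequence $0\to\cH'\to\cH\to\cH''\to0$ one has, with supports,
$$\Lambda_j(\cH)=\sum_{a+b=j}\Lambda_a(\cH')\Lambda_b(\cH'')\ .$$
\end{lemma}

{\bf Proof.} (1) On the flag bundle, $\widetilde Z_j$ is cut out successively by sections of the bundles $\operatorname{Hom}(H_{i-1}^{(p)},H_{i-1}/H_i)$, see (\ref{eflag}). Let $x_1,\dots,x_g$ be the Chern roots of $\cH$. The push-forward of the product of the Euler classes is
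$$(1-p)^j\sum_{a_1,\dots,a_j}\ \prod_{i=1}^j\Big(x_{a_i}\prod_{b\ne a_1,\dots,a_i}\frac{x_{a_i}-px_b}{x_{a_i}-x_b}\Big)\ ,$$
summed over sequences of distinct indices. This is the Hall--Littlewood polynomial $Q_{(1^j)}(x;p)=\prod_{i\le j}(1-p^i)\cdot e_j(x)$, see \cite[III, \S2]{Mac}. It equals $\kappa_jc_j(\cH^\vee)$.

(2) The space of block triangular matrices meets $Z_j$ in the union of the irreducible varieties where the diagonal blocks lie in $Z_a$ and $Z_b$, $a+b=j$. This intersection is proper. So $\zeta_j(\cH)=\sum m_{ab}\zeta_a(\cH')\zeta_b(\cH'')$, with integers $m_{ab}$ independent of the bundles. The products $c_a(\cH')c_b(\cH'')$ satisfy no universal linear relation, and (1) gives $m_{ab}=\kappa_j/(\kappa_a\kappa_b)$. \proofend

Let $U\subset V_h$ be the smooth open set of immersions. For $g\ge h$, let $\pi:M\to U$ be the space of stable maps of genus $g$ and degree one to the fibres of the universal curve over $U$. The map $\pi$ is proper. On $M$ we have a Frobenius-equivariant sequence as in Lemma \ref{lclass}, where $\cH'$ is pulled back from $U$ and $\cH''$ has rank $g-h$.

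\begin{lemma}\label{lghost}
The space $M$ is open in $\Mb_g(\Sig,D)$. For the virtual class restricted from $\Mb_g(\Sig,D)$,
$$\pi_*\big(c_{g-h}(\cH'')\cap[M]^{\vir}\big)=\sigma_{g-h}[U],\qquad\sum_{i\ge0}\sigma_iu^{2i}=S(u)^{2h-2-DK}\ .$$
\end{lemma}

{\bf Proof.} We work over $R$. The map $M\to\Mb_g(\Sig,D)$ is injective and preserves automorphisms. To see that it is \'etale, take a point $\psi:C'\to\hat C$ of $M$ and a deformation $C'_T\to\Sig$ of $\bn\psi$ over an Artinian base $T$. Since $\bn$ is an immersion, some local function on $\Sig$ is an \'etale coordinate on $\hat C$. It defines a local flat deformation $\hat C_T$ and a map $\cO_{\hat C_T}\to\psi_*\cO_{C'_T}$. As $\psi_*\cO_{C'}=\cO_{\hat C}$, induction on the length of $T$ shows that this map is an isomorphism. So the deformation factors uniquely through a deformation of $\bn$, with source $(\hat C,\psi_*\cO_{C'_T})$.

Since $U$ is smooth over $R$, it suffices to prove the formula in characteristic zero. Let $\mathcal N$ be the normal bundle of $\bn$. The sequence $0\to T_{\hat C}\to\bn^*T_\Sig\to\mathcal N\to0$ shows that $[M]^{\vir}$ restricts on a fibre of $\pi$ to $e(H^1(\psi^*\mathcal N))\cap[\Mb_g(\hat C,1)]^{\vir}$. Hence
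$$\sigma_i=\int_{[\Mb_{h+i}(\hat C,1)]^{\vir}}c_{2i}\big(-H^\bullet(\psi^*(\mathcal N\oplus\cO))\big)\ .$$
For any bundle of rank two and degree $e$ in place of $\mathcal N\oplus\cO$, these integrals depend only on $h$ and $e$, and their generating series is $S(u)^e$ by Pandharipande's formula for degenerate contributions \cite{Pa}. Here $e=2h-2-DK$. \proofend

\section{Counting curves on $\PP^2_{a,1}$}

Let $\Sig=\PP^2_{a,1}$, $a\ge6$, be the blow-up of $a$ generic points of a smooth conic and of a generic point of the plane. Let $E$ be the strict transform of the conic. The class $P=-(K+E)$ defines the pencil of lines through the last point, and $PE=2$.

Fix a class $D$ with $PD>0$, a genus $g$, and sequences $\alpha,\beta$ of nonnegative integers with $\sum i(\alpha_i+\beta_i)=DE$. Put
$$\|\beta\|=\sum\beta_i,\qquad\beta!=\prod\beta_i!,\qquad n=PD+\|\beta\|+g-1\ .$$
Take generic points $\bp=(p_{ij})_{j\le\alpha_i}$ of $E$ and adjoin them to $\kk_0$. Then take generic points $z_1,\dots,z_n$ of $\Sig$. Let $\mathcal V$ be the scheme of maps $\bn:\hat C\to\Sig$ of class $D$, birational onto the image, where $\hat C$ is smooth of genus $g$ and has distinct marked points such that
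$$\bn^*E=\sum_{j\le\alpha_i}i\,\hat p_{ij}+\sum_{j\le\beta_i}i\,\hat q_{ij},\qquad\bn(\hat p_{ij})=p_{ij},\qquad\bn(\hat z_i)=z_i\ .$$
In characteristic zero, $\mathcal V$ is reduced by \cite[Proposition 2.1]{SS}. It has $\beta!\,N_\Sig(D,g,\alpha,\beta)$ points, where $N_\Sig(D,g,\alpha,\beta)$ is the number computed by the recursion \cite[Theorem 2.1]{SS}.

\begin{theorem}\label{trel}
In every characteristic, $\mathcal V$ is finite of length $\beta!\,N_\Sig(D,g,\alpha,\beta)$.
\end{theorem}

{\bf Proof.} {\it Step 1: Dimension count.} A general member of $|P|$ forms a cycle with $E$. Take a nonconstant map of class $D_i$ from a smooth curve $C_i$ of genus $g_i$, with image $\bar C_i\ne E$. Let $\ell_i$ be the number of points of $C_i$ over $E\setminus\bp$. Proposition \ref{pdim}, applied to $\bar C_i$, gives
\begin{equation}\label{erel}
\td\bar C_i\le PD_i+g_i+\ell_i-1\ .
\end{equation}
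Here we use that each component of a member of $|P|$ meets $E\setminus\bp$, because $\bp$ is generic. If $PD_i>0$, the inequality is strict when the map is not birational, and also when $\bar C_i$ contains a $\kk_0$-point of $E\setminus\bp$.

In particular, $\mathcal V$ is finite. Lift all the data to $R$. The resulting scheme $\mathcal V_R$ has virtual relative dimension zero: it is locally defined by $N$ equations in a smooth $R$-scheme of relative dimension $N$. So it is flat. It remains to show that the stable limit $\bn:\hat C\to\Sig$ of any point of its generic fibre belongs to $\mathcal V$.

\smallskip
{\it Step 2: The limit does not contain $E$.} Let $m$ be the multiplicity of $E$ in $\bn_*\hat C$, and let $C_i$ be the normalizations of the other non-contracted components. Call a {\it junction} a connected component of the union of $\bn^{-1}(E)$, the nodes and the contracted components. Let $s_J\ge1$ be the number of points of the curves $C_i$ on a junction $J$. With $p_a=0$ for a point, we have
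$$g-1=\sum_i(g_i-1)+\sum_J\big(p_a(J)+s_J-1\big)\ .$$
Call $J$ {\it free} if it is mapped into $E$ but not into $\bp$, and let $t$ be the number of free junctions. A free junction mapped to a point contains some $\hat q_{ij}$, by conservation of the local intersection number with $E$. So $t\le m+\|\beta\|$. Summing (\ref{erel}), we get
$$n\le(PD-2m)+g-1+t\le n-m\ .$$
Thus $m=0$ and all these inequalities are equalities. All junctions have genus zero, the non-free ones have $s_J=1$, and the points $\hat q_{ij}$ lie in distinct free junctions.

\smallskip
{\it Step 3: The limit is smooth.} Let $s_J\ge2$, and put $x=\bn(J)\in E\setminus\bp$. If $x$ is not defined over $\kk_0$, add it to $\bp$ and to $\kk_0$. Then $\sum\ell_i$ drops by at least two, and summing (\ref{erel}) gives $n-1\le n-2$. So $x$ is defined over $\kk_0$. Since (\ref{erel}) is an equality, no $C_i$ with $PD_i>0$ meets $J$.

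Such a $C_i$ exists, as $PD>0$. By connectedness it is the only non-contracted component and it is smooth. It is birational onto its image, again by the equality in (\ref{erel}). The rest of $\hat C$ consists of rational tails with at most one marked point each, and by stability there are none. \proofend

The multiplicities cannot be omitted here. For $p=2$, only one tangent to the conic passes through a generic point, and it counts twice.

\section{Counting curves on del Pezzo surfaces}

\begin{theorem}\label{tgenus}
On every del Pezzo surface in every characteristic,
$$N_g(\Sig,D)=GW_g(\Sig,D)$$
for all effective $D\ne0$ and all $g\ge0$. Suppose that $-DK\ge4$ and that $\Sig$ satisfies (G), as does a generic surface of any degree. Then exactly $GW_g(\Sig,D)$ integral curves of class $D$ and genus $g$ pass through $n(D,g)$ generic points, and they are all immersed.
\end{theorem}

{\bf Proof.} Apply Proposition \ref{pdeg} to the genus. It shows that the intersection of the $n=n(D,g)$ divisors $H_{z_i}$ lies in $V_g$. There the moduli space has the expected dimension. So it is a local complete intersection, and the degree of the virtual intersection is the length.

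Under the additional assumptions, each counted curve $C$ is immersed by Proposition \ref{pimm}, and its normal bundle $\mathcal N$ has $h^0(\mathcal N)=n$. Since $\td C=n$, the points $z_i$ are independent generic points of $C$. So the tangent space $H^0(\mathcal N(-\sum z_i))$ to the intersection vanishes. \proofend

\begin{theorem}\label{trank}
Let $\Sig$ satisfy (O); for instance, let it be a generic del Pezzo surface of degree $\ge3$, or of degree $2$ with $p$ odd. Then, for all $f\ge0$ and all $D$ with $-DK\ge4$,
\begin{equation}\label{emain}
\sum_{g\ge f}\frac{N_{g,f}(\Sig,D)}{\kappa_{g-f}}\,(q-2+q^{-1})^{g-f}
=S(u)^{2-2f+DK}\sum_{g\ge f}GW_{g,f}(\Sig,D)\,(-u^2)^{g-f}\ ,
\end{equation}
where $q=e^{iu}$.
\end{theorem}

{\bf Proof.} Let $n=n(D,f)$. By Lemma \ref{lclass}(1), $GW_{g,f}(\Sig,D)$ is the degree of
$$\Lambda_{g-f}(\cH)\,H_{z_1}\cdots H_{z_n}\cap[\Mb_g(\Sig,D)]^{\vir}\ .$$
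This class is supported on the stable maps of $p$-rank $\le f$ through $z_1,\dots,z_n$. By Propositions \ref{pdeg} and \ref{pimm}, the support lies in finitely many disjoint fibres $\pi^{-1}(C)$. Here $C$ runs over the immersed curves of $p$-rank $f$ and of genus $h$, $f\le h\le g$, through these points.

Apply Lemma \ref{lclass}(2) near $\pi^{-1}(C)$. A nonzero term has $a\le h-f$, because $C$ has $p$-rank $f$. It has $b\le g-h$, because $\cH''$ has rank $g-h$. Since $a+b=g-f$, only one term remains:
$$\Lambda_{g-f}(\cH)=\Lambda_{h-f}(\cH')\,\Lambda_{g-h}(\cH'')\ .$$
The first factor and the divisors $H_{z_i}$ are pulled back from $U$, where their supports meet in the isolated point $C$. So we may forget the support of the second factor and push forward by $\pi$. By Lemmas \ref{lclass}(1) and \ref{lghost}, the contribution of $C$ to $GW_{g,f}$ is
$$(-1)^{g-h}\sigma_{g-h}\,\frac{\mu(C)}{\kappa_{h-f}}\ .$$
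Therefore
$$\sum_{g\ge f}GW_{g,f}\,(-u^2)^{g-f}=\sum_{h\ge f}\frac{N_{h,f}}{\kappa_{h-f}}\,(-u^2)^{h-f}S(u)^{2h-2-DK}\ .$$
This is (\ref{emain}), since $q-2+q^{-1}=-u^2S(u)^2$. \proofend

Formula (\ref{emain}) gives $N_{g,f}$ as an explicit linear combination of $GW_{f,f},\dots,GW_{g,f}$. Since $\Sig_{\mathbb C}$ is deformation equivalent to a toric surface, each of these is a finite graph sum by virtual localization \cite{GP}. The right-hand side of (\ref{emain}) is normalized in the same way as the BPS polynomials of Arg\"uz and Bousseau \cite{AB}.

For plane curves of degree $d$, it is the Block--G\"ottsche polynomial $BG_{d,f}(q)$, the refined count of connected floor diagrams of degree $d$ and genus $f$. This is \cite[Theorem 1.1 and \S5]{Bo}, stated there for invariants relative to a line, with simple unassigned contacts. They agree with the absolute ones. Indeed, in the degeneration to the normal cone of the line, the dimension count and the relation $\lambda_g^2=0$, $g>0$, leave only simple rational fibres in the ruled component.

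\begin{corollary}
Let $d\ge3$ and $0\le f\le g\le g_d=\binom{d-1}2$. In every characteristic there are immersed integral plane curves of degree $d$, genus $g$ and $p$-rank $f$. They form a family of pure dimension $3d+f-1$. For smooth curves,
$$N_{g_d,f}(\PP^2,d)=\binom{g_d}{f}\prod_{i=1}^{g_d-f}(p^i-1)\ .$$
\end{corollary}

{\bf Proof.} The Laurent polynomial $BG_{d,f}$ is symmetric, has nonnegative coefficients, and has leading term $\binom{g_d}fq^{g_d-f}$, see \cite{IM}. Each $q^j+q^{-j}$ is a polynomial of degree $j$ in $q-2+q^{-1}$ with positive coefficients. So Theorem \ref{trank} gives $N_{g,f}>0$ and the stated value. The dimension is given by Corollary \ref{cdim}. \proofend

\begin{example}
For plane quartics,
$$BG_{4,0}=q^{\pm3}+13q^{\pm2}+94q^{\pm1}+404,\quad BG_{4,1}=3q^{\pm2}+33q^{\pm1}+153,$$
and $BG_{4,2}=3q^{\pm1}+21$, where $q^{\pm j}$ means $q^j+q^{-j}$. The values of $N_{g,f}/\kappa_{g-f}$ are:
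\begin{center}
\begin{tabular}{|l||c|c|c|c|}
\hline $g$ & 0 & 1 & 2 & 3\\ \hline
$f=0$ & 620 & 155 & 19 & 1\\ \hline
$f=1$ & & 225 & 45 & 3\\ \hline
$f=2$ & & & 27 & 3\\ \hline
$f=3$ & & & & 1\\ \hline
\end{tabular}
\end{center}
Thus $155(p-1)$ supersingular elliptic quartics, counted with multiplicities, pass through $11$ generic points. This agrees with the Eichler--Deuring mass formula: the $j$-invariant has degree $3\cdot620$ on this family, and $3\cdot620/12=155$.
\end{example}

\begin{remark}\label{ropen}
We have not proved (\ref{emain}) in degree $1$, or in degree $2$ for $p=2$. For generic such surfaces, Corollary \ref{cdim} and Theorem \ref{tgenus} apply in full. What is missing is to exclude, for $f<g$, singular branches at points which lie on no ordinary anticanonical curve. We also do not know whether $\mu(C)$ is always $1$ when $f<g$.
\end{remark}

\end{document}
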